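\documentclass{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,url}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\Gal{\operatorname{Gal}}
\def\SL{\operatorname{SL}}
\def\disc{\operatorname{disc}}
\def\nr{\operatorname{nr}}
\renewcommand{\Re}{\mathrm{Re}}
\renewcommand{\Im}{\mathrm{Im}}
\def\eps{\varepsilon}
\def\E{\mathbb{E}}
\def\Q{\mathbb{Q}}
\def\cC{\mathcal{C}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cK{\mathcal{K}}
\def\half{\tfrac{1}{2}}

\begin{document}

\title[Almost all central Rankin-Selberg values are nonzero]%
{Almost all critical central values of \\
Rankin-Selberg L-functions are nonzero}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
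  Fix weights $k,l \geq 2$ of opposite parity. We prove
  unconditionally that $L(f \otimes g,\half) \neq 0$ for $100\%$ of
  the pairs $(f,g)$ of holomorphic newforms of these weights and of
  arbitrary level and nebentypus, ordered by either the maximum or
  the product of the two levels. The proof uses inertia groups to
  conjugate $g$ without moving $f$, and shows that a mollified central
  value, averaged over these conjugates, is nearly always close to $1$.
\end{abstract}
\maketitle

\tableofcontents

In a natural family of automorphic $L$-functions, one expects the
central value to vanish only rarely, unless the functional equation
forces it to. Results in this direction come in three strengths. One
may show that the central value is nonzero for
\begin{enumerate}
\item at least one member of the family,
\item a positive proportion of its members, or
\item all of its members outside a set of density zero.
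\end{enumerate}

This paper proves a result of the third kind for the Rankin-Selberg
convolutions $L(f \otimes g,s)$ of two holomorphic newforms. We start
from the work of Nelson \cite{Ne}, who asked whether the exact averages
that Michel-Ramakrishnan \cite{MR} and Feigon-Whitehouse \cite{FW} had
found for dihedral $g$ persist for general $g$. They do when the
weights have opposite parity, which is the case in which $s = 1/2$ is
critical in Deligne's sense. We show that under the same parity
condition, the individual values that make up such averages are almost
never zero.

Here is what was known about non-vanishing.
\begin{enumerate}
\item[(I)] The formulas of \cite{MR,FW,Ne} give results of the first
  kind. For instance, let $g$ be an eigenform of level one and weight
  $l$, let $k > l$ be odd, and let $\chi$ be an odd primitive
  character modulo $N$. By \cite{Ne}, the harmonic average of
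  $L(f \otimes g,\half)$ over the newforms $f \in S_k(N,\chi)$ is
  exactly $L(\chi,1)$, so one of these values is nonzero.
\item[(II)] Mollified moments give results of the second kind. For
  fixed $g$, Kowalski-Michel-VanderKam \cite{KMV} obtained a positive
  proportion as $f$ runs over newforms of large prime level, and
  Wang-Wang \cite{WW} recently obtained the proportion $0.33$ in the
  weight aspect. For the degree two values $L(f,\half)$ on
  $\Gamma_1(q)$, Zhou \cite{Zh} has reached the harmonic proportion
  $1/2$.
\item[(III)] Results of the third kind are known for twists of a fixed
  form by characters, as in the work of Rohrlich \cite{Ro}, Chinta
  \cite{Ch} and Cornut-Vatsal \cite{CV}. Jin \cite{Ji} and Xue
  \cite{Xu} have recently proved such results for the degree two
  $L$-functions of level one forms and their quadratic twists, by
  means of congruences modulo $2$.
\end{enumerate}
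We know of no earlier result of the third kind for the convolutions of
two general cusp forms.

Let $H_k(N)$ be the set of normalized newforms
$f = \sum \lambda_f(n) n^{(k-1)/2} e(nz)$ of weight $k$, exact level
$N$ and any nebentypus; here $e(z) = e^{2 \pi i z}$. For
$f \in H_k(N)$ of nebentypus $\chi$ and $g \in H_l(D)$ of nebentypus
$\psi$, we follow \cite{Ne} in setting
\begin{equation}\label{eq:def}
  L(f \otimes g,s) = L(\chi \psi,2s) \sum_{n \geq 1}
  \frac{\lambda_f(n) \lambda_g(n)}{n^s},
\end{equation}
with $\chi\psi$ regarded as a character modulo $ND$. This differs from
the automorphic $L$-function by finitely many Euler factors, none of
which has a zero or a pole at $s = 1/2$. Our results therefore hold for
either normalization. The simplest of them is the following.

\begin{theorem}\label{thm:simple}
  Let $k,l \geq 2$ be integers of opposite parity. Among the pairs
  $(f,g)$ of newforms of weights $k$ and $l$ whose levels are at most
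  $T$, the proportion for which
  \[
  L(f \otimes g,\half) \neq 0
  \]
  tends to $1$ as $T \rightarrow \infty$.
\end{theorem}

There are $\asymp T^6$ such pairs. They are counted without harmonic
weights, and the levels need not be squarefree or coprime. Besides
Theorem \ref{thm:simple}, we prove the following.
\begin{itemize}
\item The two levels may have very different sizes, provided that each
  is at least a fixed power of the other (Theorem \ref{thm:boxes}).
  Hence one may also order the pairs by the product of their levels
  (Corollary \ref{cor:product}).
\item When $g$ has prime level $D$ and $D-1$ has a large prime factor,
  the bound for the number of vanishing values saves a power
  (Corollary \ref{cor:power}).
\item There is a version for an individual form $g$ whose nebentypus
  has order divisible by a large prime (Theorem
  \ref{thm:individual}). It allows weight one, and so covers theta
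  series of mixed signature characters of real quadratic fields.
\end{itemize}

We use Shimura's theorem \cite{Sh} that the vanishing of a critical
value is invariant under Galois conjugation. The idea of averaging over
conjugates for this reason is Rohrlich's \cite{Ro}, and that of
mollifying such an average is Chinta's \cite{Ch}; see also \cite{CN}.
In those works one form is fixed and the object conjugated is a
Dirichlet character, whose orbit is explicit. Here both objects are
cusp forms, and very little is known about their orbits or about how
their Hecke fields intersect. The new points are that inertia groups
conjugate one form while fixing the other, and that the resulting
averages can be controlled knowing only how the nebentypus varies in an
orbit. The exact formulas of \cite{Ne} are not used.

In \S\ref{sec:main} we state the analytic theorem on which everything
rests, and in the rest of \S\ref{sec:results} we state its
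applications. The proofs occupy \S\ref{sec:proofs}, which opens with an
outline.

\section{Results}\label{sec:results}

\subsection{Main result}\label{sec:main}
Throughout, $f$ is a newform of weight $k$, level $N$ and nebentypus
$\chi = \chi_f$, and $g$ is a newform of weight $l$, level $D$ and
nebentypus $\psi = \psi_g$. Implied constants may always depend on $k$
and $l$. We put
\[
\cF_k(X) = \bigcup_{X/2 < N \leq X} H_k(N).
\]
For $k \geq 2$ and large $X$, this set has $\asymp X^3$ elements. Given
$f$ and $g$, we write
\[
N = N_0 N', \qquad D = D_0 D',
\]
where $N_0$ and $D_0$ are the largest divisors of $N$ and $D$ composed
of primes that divide both levels. We call $(N_0,D_0)$ the \emph{common
part} of $(f,g)$.

An \emph{$(X,\eta)$-packet} is a nonempty set $\cC$ of newforms, all of
the same weight and level, such that no character is the nebentypus of
more than $2 X^{-\eta} |\cC|$ of them. In particular
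$|\cC| \geq X^\eta/2$.

\begin{theorem}\label{thm:packets}
  Fix distinct integers $k \geq 2$ and $l \geq 1$, a number
  $\eta \in (0,1]$, and positive integers $N_0,D_0$. Put
  $\delta = 10^{-5} \eta^3$. Let $1 \leq Y \leq X$, and let $\cG$ be a
  set of newforms of weight $l$ and level at most $Y$, partitioned
  into $(X,\eta)$-packets. Then the number of pairs
  $(f,g) \in \cF_k(X) \times \cG$ with common part $(N_0,D_0)$ such
  that
  \[
  L(f \otimes g',\half) = 0
  \quad \text{for every $g'$ in the packet of $g$}
  \]
  is
  \[
  \ll_{\eta,N_0,D_0} X^{3-\delta} \left( |\cG| + Y^4/X \right).
  \]
\end{theorem}

\begin{remark}
  The trivial bound is $X^3 |\cG|$. The term $Y^4/X$ is harmless when
  $|\cG| \gg Y^3$, and for any $\cG$ when $Y \leq X^{1/4}$. The theorem
  involves neither a parity condition nor Galois theory, and the
  partition is arbitrary. We have not tried to optimize $\delta$.
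\end{remark}

\subsection{Application: almost all pairs}
In this subsection $k,l \geq 2$ have opposite parity. Either weight may
be the larger.

\begin{theorem}\label{thm:boxes}
  Fix $\alpha \in (0,1]$. As $X \rightarrow \infty$, we have uniformly
  for $X^\alpha \leq Y \leq X$
  \[
  \# \{ (f,g) \in \cF_k(X) \times \cF_l(Y) :
  L(f \otimes g,\half) = 0 \} = o(X^3 Y^3).
  \]
\end{theorem}

For coprime levels the conductor of $L(f \otimes g,s)$ is $(ND)^2$, so
the following ordering is also natural.

\begin{corollary}\label{cor:product}
  Among the pairs $(f,g)$ of newforms of weights $k$ and $l$ with
  $N D \leq T$, the proportion for which $L(f \otimes g,\half) \neq 0$
  tends to $1$ as $T \rightarrow \infty$.
\end{corollary}

We obtain no explicit rate in Theorem \ref{thm:boxes}, mainly because
of the levels $D$ for which $\varphi(D)$ has only small prime factors.
Avoiding them gives a power saving.

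\begin{corollary}\label{cor:power}
  There are $O(X^{6 - 10^{-7}})$ pairs
  $(f,g) \in \cF_k(X) \times \cF_l(X)$ such that $D$ is prime, $D-1$
  has a prime factor exceeding $X^{1/3}$, and
  $L(f \otimes g,\half) = 0$.
\end{corollary}

\subsection{Application: twists by an individual form}

\begin{theorem}\label{thm:individual}
  Let $k \geq 2$ and $l \geq 1$ have opposite parity. Fix
  $\eta \in (0,1/4)$ and put $\delta = 10^{-5} \eta^3$. For every
  $X \geq 2$ and $\kappa \in (0,1)$ there is a set $\mathcal{E}$ of
  $O_\eta(1/\kappa)$ primes with the following property. Let $g$ be any
  newform of weight $l$ and level $D \leq X^{1/4}$ whose nebentypus has
  order divisible by a prime $r > X^\eta$ with $r \notin \mathcal{E}$.
  Then
  \[
  \# \{ f \in \cF_k(X) : (N,D) = 1, \ L(f \otimes g,\half) = 0 \}
  \ll_\eta (\kappa + X^{-\delta}) X^3.
  \]
\end{theorem}

\begin{example}
  Let $g$ be the weight one theta series of a finite order Hecke
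  character of mixed signature of a real quadratic field. Its
  nebentypus is the restriction of that character to $\Q$, times the
  quadratic character of the field. Theorem \ref{thm:individual}
  applies, for every even $k$, when the level of $g$ is at most
  $X^{1/4}$ and the order of the restriction has a prime factor
  $r > X^\eta$ outside $\mathcal{E}$. This complements the stable
  average of \cite{Ne} for such theta series, in which the restriction
  is quadratic.
\end{example}

\begin{remark}
  We do not treat a form $g$ that stays fixed as
  $X \rightarrow \infty$, or a family of forms $f$ with prescribed
  nebentypus. Our theorems therefore do not contain those of
  \cite{KMV,WW}. For weights of equal parity, the only missing
  ingredient is the Galois invariance of vanishing.
\end{remark}

\section{Proofs}\label{sec:proofs}

\subsection{The basic idea}
Suppose that $L(f \otimes g,\half) = 0$. By Shimura's theorem, also
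$L(f \otimes g^\sigma,\half) = 0$ for every automorphism $\sigma$ that
fixes $f$. For most $g$, the order of the nebentypus is divisible by a
prime $r > X^\eta$. The orbit of $g$ under an inertia group at $r$ is
then a packet. On the other hand, the root discriminant of the Hecke
field of $f$ is at most a fixed power of $X$, and it follows that the
inertia group fixes $f$ for nearly all pairs $(f,r)$. Thus a single
vanishing value nearly always forces vanishing on a whole packet. This
reduces the applications to Theorem \ref{thm:packets}.

To prove that theorem, we multiply $L(f \otimes g,\half)$ by a short
mollifier and show that the average of the product over a packet is
close to $1$ in mean square. The Fourier coefficients of the members of
any large set of newforms cancel one another for most $n$ (Lemma
\ref{lem:packet}). A large sieve inequality in $f$ converts this into
the required bound.

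The main analytic obstacle is that the sums involved have length up to
about $N^2$, and Iwaniec-Li \cite{IL} showed that the optimal large
sieve inequality on $\Gamma_1(N)$ is false in that range. We prove a
weighted substitute (Lemma \ref{lem:long}) which confines the failure
to a small set of frequencies. On that set we use instead the
cancellation in additive twists of $g$ (Lemma \ref{lem:wilton}).
Finally, the first terms of the dual sum in the approximate functional
equation are handled by the factor $\psi_g(N')$ in the root number.

Below, $\eps$ is an arbitrarily small positive number, not necessarily
the same at each occurrence, on which implied constants may depend. We
write $\E_{g \in \cC}$ for the average over $\cC$, $\tau$ for the
divisor function, and $d\mu = y^{-2} \, dx \, dy$.

\subsection{On some known results}\label{sec:known}
We use the following facts.

\medskip
\noindent (A) The local components of a holomorphic newform are
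tempered \cite{De,DS,Ca}. In particular $|\lambda_f(n)| \leq \tau(n)$.
For all $m,n \geq 1$,
\begin{equation}\label{eq:hecke}
  \lambda_f(m) \lambda_f(n) = \sum_{a | (m,n)} \chi(a) \lambda_f(mn/a^2).
\end{equation}

\medskip
\noindent (B) The number of $f \in H_k(N)$ with a given nebentypus is
$\ll N \prod_{p | N} (1 + 1/p)$. Hence $|H_k(N)| \ll N^2$. For
$k \geq 2$ and large $N$, one has $|H_k(N)| \asymp N^2$ \cite{Ma}.

\medskip
\noindent (C) By the Rankin-Selberg method and convexity
\cite[Ch.~5]{IK}, one has
$\int_{\Gamma_0(N) \backslash \mathbb{H}} y^k |f|^2 \, d\mu \ll
N^{1+\eps}$. Thus $\|f\|^2 \ll N^{2+\eps}$, where for a cusp form $h$
of weight $k$ on $\Gamma_1(N)$ we put
$\|h\|^2 = \int_{\Gamma_1(N) \backslash \mathbb{H}} y^k |h|^2 \, d\mu$.
Distinct elements of $H_k(N)$ are orthogonal.

\medskip
\noindent (D) The finite part of the automorphic Rankin-Selberg
$L$-function of $f$ and $g$ is $H(s) L(f \otimes g,s)$, where $H(s)$ is
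a product of at most eight factors $(1 - c p^{-s})^{\pm 1}$,
$|c| \leq 1$, for each prime $p | (N,D)$. Its conductor $Q$ is at most
$(ND)^2$. Put
\[
\gamma(s) = (2 \pi)^{-2s} \Gamma \left( s + \tfrac{|k-l|}{2} \right)
\Gamma \left( s + \tfrac{k+l}{2} - 1 \right), \qquad
\Lambda(s) = Q^{s/2} \gamma(s) H(s) L(f \otimes g,s).
\]
Unless $g$ is the newform $\bar{f}$ with complex conjugate
coefficients, $\Lambda$ is entire and bounded in vertical strips. It
satisfies $\Lambda(s) = W \overline{\Lambda(1 - \bar{s})}$, where $W$ is
the product of the local root numbers. The local factors are those of
the tensor product of the local Weil-Deligne parameters. See
\cite{Ja,He,BH} and \cite[Ch.~5]{IK}.

\medskip
\noindent (E) The Fourier coefficients $a_n(f) = \lambda_f(n) n^{(k-1)/2}$
are integers in a number field, and $\Gal(\overline{\Q}/\Q)$ permutes
$H_k(N)$ by acting on them. The nebentypus of $f^\sigma$ is
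$\chi^\sigma$. Let $k > l$, and let $m$ be an integer with
$(k+l)/2 - 1 < m < k$. Shimura \cite[Thm 3]{Sh} proved that the value
at $s = m$ of $\sum a_n(f) a_n(g) n^{-s}$, divided by $\pi^k$ times the
Petersson product $\langle f,f \rangle$ (normalized by the volume), is
algebraic and Galois equivariant in $(f,g)$. If $k - l$ is odd, we may
take $m = (k+l-1)/2$, which corresponds to $s = 1/2$ in \eqref{eq:def}.
In that case $\chi \psi$ is odd, so $L(\chi \psi,1)$ is finite and
nonzero. As \eqref{eq:def} is symmetric in $f$ and $g$, we conclude that
for any weights of opposite parity and any $\sigma$,
\begin{equation}\label{eq:shimura}
  L(f \otimes g,\half) = 0
  \quad \Longleftrightarrow \quad
  L(f^\sigma \otimes g^\sigma,\half) = 0.
\end{equation}

\subsection{Some mean value estimates}
The first estimate is standard.

\begin{lemma}\label{lem:short}
  For $A \geq 1$ and any complex numbers $c(a,n)$,
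  \[
  \sum_{f \in H_k(N)} \Big| \sum_{a \leq A} \sum_{n \leq N}
  c(a,n) \chi_f(a) \lambda_f(n) \Big|^2
  \ll N^{1+\eps} (N + A) \sum_{a,n} |c(a,n)|^2.
  \]
\end{lemma}

\begin{proof}
  The region $0 \leq x < 1$, $y > 1/N$ injects into
  $\Gamma_0(N) \backslash \mathbb{H}$. By Parseval, every
  $h \in S_k(N,\chi)$ therefore satisfies
  $\sum_{n \leq N} |\lambda_h(n)|^2 \ll
  \int_{\Gamma_0(N) \backslash \mathbb{H}} y^k |h|^2 \, d\mu$.
  By Bessel's inequality and (C), the forms of nebentypus $\chi$
  contribute $\ll N^{1+\eps} \sum_n |\sum_a c(a,n) \chi(a)|^2$. Sum over
  $\chi$ and use orthogonality of characters.
\end{proof}

For longer sums we need a weight. Let $\|x\|_{\mathbb{T}}$ be the
distance from $x$ to the nearest integer. For $N > 10$ and $Z \geq 1$,
put
\[
\nu(x) = 2 \, \# \{ 1 \leq t \leq 4Z/N : \|t x\|_{\mathbb{T}} \leq 5/N \}.
\]

\begin{lemma}\label{lem:long}
  Let $(c_n)_{n \geq 1}$ be finitely supported, and put
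  \[
  B(x) = \sum_n c_n (n/Z)^{-(k-1)/2} e^{2 \pi n/Z} e(-nx).
  \]
  Then
  \begin{equation}\label{eq:long}
    \sum_{f \in H_k(N)} \Big| \sum_n c_n \lambda_f(n) \Big|^2
    \ll N^{2+\eps} \int_0^1 |B(x)|^2 (1 + \nu(x)) \, dx.
  \end{equation}
  Moreover,
  \begin{equation}\label{eq:nu}
    \int_0^1 \nu(x)^2 \, dx \ll \frac{Z^2}{N^4} + \frac{Z \log (2Z)}{N^2}.
  \end{equation}
\end{lemma}

\begin{proof}
  Let $h$ be any cusp form of weight $k$ on $\Gamma_1(N)$, and put
  $F(z) = y^{k/2} h(z)$. Its Fourier expansion gives
  \[
  \sum_n c_n \lambda_h(n) = Z^{1/2} \int_0^1 B(x) F(x + i/Z) \, dx.
  \]
  By Cauchy-Schwarz, Bessel's inequality and (C), the estimate
  \eqref{eq:long} follows from
  \begin{equation}\label{eq:horocycle}
    \int_0^1 \frac{|F(x + i/Z)|^2}{1 + \nu(x)} \, dx \ll Z^{-1} \|h\|^2.
  \end{equation}

  Let $\Gamma_\infty$ be the group of integer translations. Let $m(z)$
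  be the number of $\beta \in \Gamma_\infty \backslash \Gamma_1(N)$ with
  $\Im (\beta z) \geq 1/(2Z)$. This function is
  $\Gamma_1(N)$-invariant. Let $\Delta_x$ be the Euclidean disc with
  center $x + i/Z$ and radius $1/(2Z)$. We claim that
  $m(z) \leq 1 + \nu(x)$ for $z \in \Delta_x$. Indeed, a nontrivial
  coset counted by $m(z)$ has bottom row $(c,d) = (\pm N t, 1 + N u)$
  with $t \geq 1$ and $|c z + d| \leq \sqrt{3}$. Hence
  $|c| \leq 2 \sqrt{3} Z$ and $|c x + d| \leq 2 \sqrt{3}$. This gives
  $t \leq 4Z/N$ and $|u \pm t x| \leq 5/N$. Since $N > 10$, the integer
  $u$ is determined by $t$ and the sign, and the claim follows.

  The mean value inequality for the holomorphic function $h$ gives
  $|F(x + i/Z)|^2 \ll \int_{\Delta_x} |F|^2 \, d\mu$. A given point lies
  in $\Delta_x$ for a set of $x$ of measure at most $1/Z$. So the left
  side of \eqref{eq:horocycle} is
  \[
  \ll \int_0^1 \int_{\Delta_x} \frac{|F|^2}{m} \, d\mu \, dx
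  \leq \frac{1}{Z}
  \int_{\Gamma_\infty \backslash \{y \geq 1/(2Z)\}} \frac{|F|^2}{m} \, d\mu
  \leq \frac{\|h\|^2}{Z},
  \]
  where the last step folds the integral onto
  $\Gamma_1(N) \backslash \mathbb{H}$.

  For \eqref{eq:nu}, put $\rho = 5/N$. For $t \leq t'$, the set of
  $x \in \mathbb{R}/\mathbb{Z}$ with
  $\|tx\|_{\mathbb{T}}, \|t'x\|_{\mathbb{T}} \leq \rho$ has measure at
  most $8 \rho^2 + 2 \rho (t,t')/t'$. To see this, we may assume that
  $(t,t') = 1$, since multiplication by $(t,t')$ preserves measure. The
  arcs around $u/t$ and $u'/t'$ meet only if
  $\|u/t - u'/t'\|_{\mathbb{T}} \leq 2 \rho/t$. This happens for at most
  $1 + 4 \rho t'$ pairs $(u,u')$, and each intersection has length at
  most $2 \rho/t'$. Now sum over $t \leq t' \leq 4Z/N$, using
  $\sum_{t \leq t'} (t,t')/t' \leq \tau(t')$.
\end{proof}

Next comes a version of Wilton's bound for additive twists which is
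uniform in the level on average. Let $\|U\|_{C^2}$ be the maximum of
$|U|$, $|U'|$ and $|U''|$.

\begin{lemma}\label{lem:wilton}
  Let $U$ be smooth and supported in $[1/2,2]$. For $l \geq 1$,
  $Z \geq 1$ and $x \in \mathbb{R}$,
  \[
  \sum_{g \in H_l(D)} \Big| Z^{-1/2} \sum_n \lambda_g(n) U(n/Z) e(nx)
  \Big|^2 \ll D^{2+\eps} \|U\|_{C^2}^2.
  \]
\end{lemma}

\begin{proof}
  We first recall why a cusp form $h$ of weight $l$ on any finite index
  subgroup $\Gamma$ of $\SL_2(\mathbb{Z})$ satisfies
  \begin{equation}\label{eq:sup}
    y^l |h(z)|^2 \ll \int_{\Gamma \backslash \mathbb{H}} y^l |h|^2 \, d\mu,
  \end{equation}
  with a constant depending only on $l$. Translating $h$ by
  $\SL_2(\mathbb{Z})$ and conjugating $\Gamma$, we may assume that
  $y \geq 1/2$. Let $w \geq 1$ be the width of the cusp $\infty$ of
  $\pm \Gamma$. The map from $\{y \geq 1/4\}/w\mathbb{Z}$ to
  $\Gamma \backslash \mathbb{H}$ has fibers of absolutely bounded size,
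  because a unimodular plane lattice has $O(1)$ primitive vectors of
  length at most $2$. If $y \leq w$, then \eqref{eq:sup} follows from
  the mean value inequality on the disc of radius $y/2$ about $z$. If
  $y > w$, note that $h$ is a power series in $e(z/2w)$ without
  constant term. The maximum principle gives
  $|h(z)| \leq e^{-\pi (y/w - 1)} \max_{\Im z' = w} |h(z')|$, which
  reduces us to the case $y = w$.

  By \eqref{eq:sup}, Bessel's inequality and (C), we have
  $\sum_{g \in H_l(D)} y^l |g(z)|^2 \ll D^{2+\eps}$ for every $z$. The
  sum over $n$ in the lemma, with its factor $Z^{-1/2}$, is the
  convolution on $\mathbb{R}/\mathbb{Z}$ of $Z^{-l/2} g(x + i/Z)$ with
  \[
  \sum_n U(n/Z) (n/Z)^{-(l-1)/2} e^{2 \pi n/Z} e(nx).
  \]
  By Poisson summation, this kernel has $L^1$-norm $O(\|U\|_{C^2})$. We
  conclude by Minkowski's inequality.
\end{proof}

The last estimate gives cancellation within a packet. It uses only the
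size of the packet.

\begin{lemma}\label{lem:packet}
  Let $\cC \subset H_l(D)$ be an $(X,\eta)$-packet with $D \leq X$, and
  let $|v(g)| \leq 1$. Then for $1 \leq Z \leq X^3$,
  \[
  \sum_{n \leq Z} \big| \E_{g \in \cC} \, v(g) \lambda_g(n) \big|^2
  \ll X^\eps Z^{1 - \eta/30}.
  \]
\end{lemma}

\begin{proof}
  We use the large sieve inequality of Duke-Kowalski \cite{DK} in the
  form
  \begin{equation}\label{eq:DK}
    \sum_{g \in H_l(D)} \Big| \sum_{n \leq T} c_n \lambda_g(n) \Big|^2
    \ll T^{1+\eps} \sum_n |c_n|^2 \qquad (T \geq X^{12}).
  \end{equation}
  Its proof is short. By duality, it suffices to bound the row sums of
  the matrix with entries
  $|\sum_n \lambda_g(n) \overline{\lambda_{g'}(n)} e^{-n/T}|$. The
  diagonal entries are $O(T^{1+\eps})$. For $g \neq g'$, apply Mellin
  inversion and shift the contour to $\Re (s) = 3/4$. By (D) and the
  convexity bound, the entry is $O(T^{3/4} D^{1/2+\eps})$. Each row sum
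  is thus $\ll T^{1+\eps} + T^{3/4} X^3$, which proves \eqref{eq:DK}.

  Let $S$ be the sum in the lemma. For $Z \leq X^\eps$ the trivial bound
  suffices, so assume $Z > X^\eps$. Put
  \[
  j = \left\lceil \frac{12 \log X}{\log Z} \right\rceil
  \leq \frac{15 \log X}{\log Z}, \qquad T = Z^j \in [X^{12},X^{15}].
  \]
  Then $j$ is bounded in terms of $\eps$. Let
  $b_n = \E_{g \in \cC} \, v(g) \lambda_g(n)$ and
  $P_g = \sum_{n \leq Z} \overline{b_n} \lambda_g(n)$, so that
  $S = \E_{g \in \cC} \, v(g) P_g$. By \eqref{eq:hecke} and the divisor
  bound,
  \[
  P_g^j = \sum_{a} \psi_g(a) \sum_{n \leq T/a^2} c(a,n) \lambda_g(n),
  \]
  with coefficients $c(a,n) \ll X^\eps$ that do not depend on $g$. Apply
  \eqref{eq:DK} for each $a \leq T^{1/2}$, and then the triangle
  inequality. This gives $\sum_g |P_g|^{2j} \ll X^\eps T^2$. By
  H\"older's inequality,
  \[
  S \leq \Big( \frac{1}{|\cC|} \sum_{g \in \cC} |P_g|^{2j} \Big)^{1/(2j)}
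  \ll X^\eps Z X^{-\eta/(2j)} \leq X^\eps Z^{1 - \eta/30}. \qedhere
  \]
\end{proof}

\subsection{Proof of Theorem \ref{thm:packets}}
In this subsection implied constants may depend on $\eta,N_0,D_0$, and
we may assume that $X$ is large. Put $G = |\cG| + Y^4/X$. Let $\Omega$
be the set of pairs in $\cF_k(X) \times \cG$ with common part
$(N_0,D_0)$. Since the members of a packet have the same level, $\Omega$
is a disjoint union of sets $\{f\} \times \cC$ with $\cC$ a packet.

\subsubsection{Two norms}
For a function $A$ on $\Omega$, define a seminorm $[A]$ by
\[
[A]^2 = \sup_v \frac{1}{X^3 G}
\sum_{\{f\} \times \cC \subset \Omega}
|\cC| \, \big| \E_{g \in \cC} \, v(g) A(f,g) \big|^2,
\]
where the supremum is over the functions $v$ on $\cG$ with
$|v| \leq 1$. We have $[\bar{A}] = [A]$ and $[A] \ll \max |A|$. Write
$L$ for the function $(f,g) \mapsto L(f \otimes g,\half)$. We shall
construct a function $M$ on $\Omega$ such that
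\begin{equation}\label{eq:goal}
  [M L - 1] \ll X^{-\delta/2}.
\end{equation}
This proves the theorem. Indeed, take $v = 1$. Each set
$\{f\} \times \cC$ on which $L$ vanishes then contributes $|\cC|$ to
the sum that defines $[ML - 1]^2$.

To separate variables, let $\|\Theta\|_*$ be the infimum of
$\sum |c_j|$ over all ways of writing
\[
\Theta(f,g) = \sum_j c_j u_j(f) v_j(g) \quad \text{on } \Omega,
\qquad |u_j|, |v_j| \leq 1.
\]
This norm is submultiplicative, is invariant under complex conjugation,
and dominates $\max |\Theta|$. From the definitions,
\begin{equation}\label{eq:module}
  [\Theta A] \leq \|\Theta\|_* [A].
\end{equation}
One factor of the root number does not separate, namely
\[
\xi(f,g) = \chi_f(D') \psi_g(N').
\]
It has absolute value $1$ on $\Omega$.

\begin{lemma}\label{lem:blocks}
  Let $\theta$ be either $1$ or $\bar{\xi}$.
  \begin{enumerate}
  \item[(a)] We have $[\xi] \ll X^{-\eta/2}$.
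  \item[(b)] For $A \geq 1$ and $|b_a| \leq 1$,
    \[
    \Big[ \theta \sum_{A < a \leq X^{1+\eps}}
    \frac{b_a \chi_f(a) \psi_g(a)}{a} \Big] \ll X^\eps A^{-1/2}.
    \]
  \item[(c)] For $1 \leq Z \leq X^{1+\eps} Y$ and $U$ as in Lemma
    \ref{lem:wilton},
    \[
    \Big[ \theta Z^{-1/2} \sum_n \lambda_f(n) \lambda_g(n) U(n/Z) \Big]
    \ll X^\eps Z^{-\eta/120} \|U\|_{C^2}.
    \]
  \end{enumerate}
\end{lemma}

\begin{proof}
  Fix $v$. The factor $\chi_f(D')$ is constant on each set
  $\{f\} \times \cC$, so it may be dropped throughout.

  (a) For a packet $\cC$ of level $D$, write
  $\E_{g \in \cC} \, v(g) \psi_g(n) = \sum_\psi c_\psi \psi(n)$, the sum
  being over characters modulo $D$. Then $\sum |c_\psi| \leq 1$ and
  $|c_\psi| \leq 2 X^{-\eta}$. Since $D \leq X$, orthogonality gives
  \[
  \sum_{n \leq X} \Big| \sum_\psi c_\psi \psi(n) \Big|^2
  \leq 2 X \sum_\psi |c_\psi|^2 \leq 4 X^{1-\eta}.
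  \]
  Each value $n$ of $N'$ arises from $O(X^2)$ forms $f$, and (a)
  follows.

  For (b) and (c), we treat each level $N \in (X/2,X]$ separately. We
  may then absorb $\overline{\psi_g(N')}$ into $v(g)$, and so assume
  that $\theta = 1$. Part (b) follows from Lemma \ref{lem:short}, with
  only the terms $n = 1$ present.

  (c) Normalize $\|U\|_{C^2} = 1$. For each packet $\cC$, apply Lemma
  \ref{lem:long} with
  $c_n = Z^{-1/2} U(n/Z) \E_{g \in \cC} \, v(g) \lambda_g(n)$. The
  function $B$ of that lemma is
  \[
  B_\cC(x) = \E_{g \in \cC} \, v(g) Z^{-1/2}
  \sum_n \lambda_g(n) U_1(n/Z) e(-nx),
  \]
  where $U_1(t) = U(t) t^{-(k-1)/2} e^{2 \pi t}$. Put
  $\Phi = G^{-1} \sum_\cC |\cC| \, |B_\cC|^2$. The level $N$ contributes
  $\ll X^{-1+\eps} \int_0^1 \Phi \, (1 + \nu)$ to the square of the
  seminorm. By Parseval and Lemma \ref{lem:packet},
  \[
  \int_0^1 \Phi \ll X^\eps Z^{-\eta/30}.
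  \]
  By Cauchy-Schwarz within each packet and Lemma \ref{lem:wilton},
  \[
  \max \Phi \ll X^\eps Y^3/G \leq X^{1+\eps}/Y.
  \]
  By \eqref{eq:nu} and $Y \leq X$, we have
  $\int_0^1 \nu^2 \ll X^{\eps} Y/X$. Therefore
  \[
  \int_0^1 \Phi \, (1 + \nu) \leq \int_0^1 \Phi +
  \Big( \int_0^1 \Phi \Big)^{1/2}
  \Big( \max \Phi \cdot \int_0^1 \nu^2 \Big)^{1/2}
  \ll X^\eps Z^{-\eta/60}.
  \]
  Summing over $N$ and taking square roots gives (c).
\end{proof}

\subsubsection{The approximate functional equation}
We regard the quantities $Q$, $W$ and $H(s)$ of (D) as functions on
$\Omega$.

\begin{lemma}\label{lem:local}
  On $\Omega$ we have $Q \asymp (ND)^2$ and
  $\|W \bar{\xi}\|_* \ll 1$. We also have
  \[
  \|H(s)^{\pm 1}\|_* \ll 1 \quad (\Re (s) \geq \tfrac{1}{4}),
  \qquad
  \|Q^{w/2}\|_* \ll X^{2 \Re (w)} \quad (0 \leq \Re (w) \leq 1).
  \]
\end{lemma}

\begin{proof}
  Use an additive character that is unramified at every finite place.
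  Let $\nr(z)$ be the unramified character whose $L$-factor is
  $(1 - z p^{-s})^{-1}$. Twisting a Weil-Deligne representation of
  conductor $p^c$ by $\nr(z)$ preserves the conductor, replaces $p^{-s}$
  by $z p^{-s}$ in the $L$-factor, and multiplies the root number by
  $z^c$ \cite{Ta}.

  Suppose that $p | N'$, and let $p^c$ be its exact power in $N$. The
  parameter of $g$ at $p$ is $\nr(z_1) \oplus \nr(z_2)$ with
  $z_1 z_2 = \psi_g(p)$. So the local conductor of the pair is
  $p^{2c}$, and its local root number is $\psi_g(p^c)$ times the square
  of that of $f$. The primes dividing $D'$ behave symmetrically, and the
  archimedean root number depends only on $k$ and $l$. Hence
  \[
  Q = (N'D')^2 Q_0, \qquad W = u(f) v(g) \xi W_0,
  \]
  where $|u| = |v| = 1$, and $Q_0$ and $W_0$ are the contributions of
  the primes $p | N_0$.

  At such a prime, $f$ and $g$ have bounded conductor. Up to unramified
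  twist, there are only finitely many indecomposable parameters of
  dimension at most two and bounded conductor. By (A), the parameters
  of $f$ and $g$ may therefore be written
  $\bigoplus_i \rho_i \otimes \nr(z_i)$ and
  $\bigoplus_j \rho_j' \otimes \nr(z_j')$, where $|z_i| = |z_j'| = 1$
  and the $\rho_i,\rho_j'$ lie in a fixed finite set of tempered
  parameters. Sort $f$ and $g$ into $O(1)$ classes according to the
  $\rho_i$ and $\rho_j'$ that occur at each $p | N_0$. The indicator
  function of a pair of classes has $\|\cdot\|_* \leq 1$. On a pair of
  classes, $Q_0$ is constant, $W_0$ is a constant times a monomial in
  the $z_i z_j'$, and $H(s)$ is a product of $O(1)$ factors
  \[
  (1 - u(f) v(g) p^{-s})^{\pm 1}, \qquad |u|,|v| \leq 1.
  \]
  For $\Re (s) \geq 1/4$, each such factor and its inverse have
  $\|\cdot\|_* \leq (1 - 2^{-1/4})^{-1}$. All of the assertions follow.
\end{proof}

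Define
\[
\cK(w) = e^{w^2} Q^{w/2}
\frac{\gamma(\half + w) H(\half + w)}{\gamma(\half) H(\half)},
\qquad
V(t) = \int_{(2)} \cK(w) t^{-w} \, \frac{dw}{2 \pi i w}.
\]
Integrate $\Lambda(\half + w) e^{w^2}/w$ over the lines
$\Re (w) = \pm 2$ and use the functional equation. This gives
\begin{equation}\label{eq:afe}
  L = A + \Theta \xi \bar{A}, \qquad
  A = \sum_{a,n \geq 1}
  \frac{\chi_f(a) \psi_g(a) \lambda_f(n) \lambda_g(n)}{a \sqrt{n}} V(a^2 n),
\end{equation}
where $\Theta = W \bar{\xi} \, \overline{H(\half)}/H(\half)$. By Lemma
\ref{lem:local}, $\|\Theta\|_* \ll 1$ and
\begin{equation}\label{eq:K}
  \|\cK(w)\|_* \ll X^{2\eps} e^{-|w|} \qquad (\Re (w) = \eps).
\end{equation}
Since $X^2 \ll Q \ll X^2 Y^2$, shifting the contour to
$\Re (w) = -1/4$ or far to the right gives
\begin{equation}\label{eq:V}
  V(t) = 1 + O((t/X)^{1/4}), \qquad V(t) \ll_j (XY/t)^j \quad (j \geq 1).
\end{equation}

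Fix a smooth function $\omega$ equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$. Put $R = X^{\eta/20}$ and
\[
A_0 = \sum_{a \leq R^2} \sum_{n \geq 1}
\frac{\chi_f(a) \psi_g(a) \lambda_f(n) \lambda_g(n)}{a \sqrt{n}}
\, \omega(n/R).
\]
By (A), we have $\|A_0\|_* \ll X^\eps R^{1/2}$.

\begin{lemma}\label{lem:tail}
  For $\theta \in \{1,\bar{\xi}\}$, we have
  $[\theta (A - A_0)] \ll X^\eps R^{-\eta/120}$.
\end{lemma}

\begin{proof}
  The function $\omega_1(t) = \omega(t) - \omega(2t)$ is supported in
  $[1/2,2]$, and
  \[
  1 = \omega(n/R) + \sum_Z \omega_1(n/Z),
  \qquad Z = 2R, 4R, 8R, \dotsc.
  \]
  Insert this into the sum $A$. By \eqref{eq:V}, the terms with
  $a > X^{1+\eps}$ or $Z > X^{1+\eps} Y$ contribute $O(X^{-1})$. We
  divide the other terms into three groups.

  The first consists of the terms with weight $\omega(n/R)$ and
  $a \leq R^2$. By \eqref{eq:V}, their sum differs from $A_0$ by
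  $\ll X^{\eps} R^{7/4} X^{-1/4} \ll X^{-1/8}$.

  For the other two groups, insert the integral defining $V$, moved to
  $\Re (w) = \eps$, and remove the factor $\cK(w)$ by \eqref{eq:module}
  and \eqref{eq:K}. For each $w$, what remains is a product of a sum
  over $a$ and a sum over $n$.

  The second group consists of the terms with weight $\omega(n/R)$ and
  $a > R^2$. The sum over $n$ has $\|\cdot\|_* \ll X^\eps R^{1/2}$. We
  bound $\theta$ times the sum over $a$ by Lemma \ref{lem:blocks}(b).
  This group contributes $\ll X^\eps R^{-1/2}$ to the seminorm.

  The third group consists of the terms with weight $\omega_1(n/Z)$,
  for $O(\log X)$ values of $Z \geq R$. The sum over $a$ has
  $\|\cdot\|_* \ll X^\eps$. We bound $\theta$ times the sum over $n$ by
  Lemma \ref{lem:blocks}(c), with $U(t) = \omega_1(t) t^{-1/2-w}$ and
  $\|U\|_{C^2} \ll (1 + |w|)^2$. This group contributes
  $\ll X^\eps R^{-\eta/120}$.
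\end{proof}

\subsubsection{The mollifier}
Write $L(f \otimes g,s)^{-1} = \sum \mu_{f,g}(m) m^{-s}$, and put
\[
P = R^{\eta/120}, \qquad
M = \sum_{m \leq P} \frac{\mu_{f,g}(m)}{\sqrt{m}}.
\]
At every prime $p$, the Euler factor of $L(f \otimes g,s)^{-1}$ is
\begin{multline}\label{eq:euler}
  1 - \lambda_f(p) \lambda_g(p) p^{-s}
  + \big( \chi_f(p) \lambda_g(p^2) + \lambda_f(p^2) \psi_g(p) \big) p^{-2s} \\
  - \chi_f(p) \lambda_f(p) \psi_g(p) \lambda_g(p) p^{-3s}
  + \chi_f(p^2) \psi_g(p^2) p^{-4s}.
\end{multline}
In particular $\|M\|_* \ll X^\eps P^{1/2}$.

\begin{lemma}\label{lem:mollify}
  We have $[M A_0 - 1] \ll X^\eps P^{-\eta/60}$.
\end{lemma}

\begin{proof}
  The Dirichlet coefficients of $A_0$ agree with those of
  $L(f \otimes g,s)$ up to $R$, and $R \geq P$. Hence
  \[
  M A_0 - 1 = \sum_{P < h \leq 2 P R^5} \frac{c_{f,g}(h)}{\sqrt{h}}
  \]
  for certain coefficients $c_{f,g}(h)$. Call $\chi_f(a) \lambda_f(n)$ a
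  monomial in $f$ of degree $a^2 n$, and similarly for $g$. By
  \eqref{eq:hecke}, a product of monomials of degrees $h_1$ and $h_2$ is
  a sum of at most $\tau(h_1)$ monomials of degree $h_1 h_2$. Together
  with \eqref{eq:euler} and the divisor bound, this shows that
  \[
  c_{f,g}(h) = \sum_{a^2 n = h} \ \sum_{b^2 m = h}
  c(a,n,b,m) \, \chi_f(a) \lambda_f(n) \, \psi_g(b) \lambda_g(m),
  \]
  where the numbers $c(a,n,b,m) \ll X^\eps$ depend on neither $f$ nor
  $g$.

  Fix $v$ and a packet $\cC$. Since $2 P R^5 \leq X/2$, Lemma
  \ref{lem:short} applies at every level $N \in (X/2,X]$. Using also
  Cauchy-Schwarz in $(b,m)$, we get
  \begin{multline*}
    \sum_{f \in \cF_k(X)} \big| \E_{g \in \cC} \, v(g) (M A_0 - 1) \big|^2 \\
    \ll X^{3+\eps} \sum_{b \geq 1} \frac{1}{b^2}
    \sum_{P/b^2 < m \leq X} \frac{1}{m}
    \big| \E_{g \in \cC} \, v(g) \psi_g(b) \lambda_g(m) \big|^2.
  \end{multline*}
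  By Lemma \ref{lem:packet} and a dyadic subdivision, the sum over $m$
  is $\ll X^\eps (P/b^2)^{-\eta/30}$. The sum over $b$ then converges,
  and the right side is $\ll X^{3+\eps} P^{-\eta/30}$.
\end{proof}

We can now prove \eqref{eq:goal}. By \eqref{eq:afe},
\[
M L - 1 = (M A_0 - 1) + M (A - A_0)
+ M \Theta \, \xi \overline{(A - A_0)} + M \Theta \overline{A_0} \, \xi.
\]
Apply Lemma \ref{lem:mollify} to the first term. For the others use
\eqref{eq:module}, together with Lemma \ref{lem:tail} for the second and
third and Lemma \ref{lem:blocks}(a) for the fourth. We obtain
\[
[M L - 1] \ll X^\eps \big( P^{-\eta/60} + P^{1/2} R^{-\eta/120}
+ (P R)^{1/2} X^{-\eta/2} \big).
\]
The second term equals $P^{-1/2}$ and the third is at most
$X^{-9\eta/20}$. The first is therefore the largest, and it equals
$X^{-\eta^3/144000}$. This proves \eqref{eq:goal}, and with it Theorem
\ref{thm:packets}. \qed

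\subsection{Proofs of applications}

\subsubsection{Ramification in Hecke fields}
For each prime $r$, fix an inertia subgroup
$I_r \subset \Gal(\overline{\Q}/\Q)$ at a place above $r$.

\begin{lemma}\label{lem:orbit}
  If the order of $\psi_g$ is divisible by a prime $r > X^\eta$, then
  the $I_r$-orbit of $g$ is an $(X,\eta)$-packet.
\end{lemma}

\begin{proof}
  Conjugation preserves the weight and the level. The group $I_r$ acts
  transitively on the primitive $r$th roots of unity, so the orbit of
  $\psi_g$ has at least $r - 1 \geq X^\eta/2$ elements. The nebentypus
  gives an equivariant map from the orbit of $g$ onto that of $\psi_g$,
  and its fibers therefore have equal size.
\end{proof}

The next lemma says that most inertia groups fix most newforms. The
discriminant bound in its proof is of a familiar type; compare
\cite[\S5]{CE} and \cite{KMRX}.

\begin{lemma}\label{lem:inertia}
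  Let $m_r(X)$ be the number of $f \in \cF_k(X)$ that are not fixed by
  $I_r$. Then for $X \geq 2$,
  \[
  \sum_r m_r(X) \log r \ll X^3 \log X.
  \]
\end{lemma}

\begin{proof}
  Let $f \in H_k(N)$, let $K$ be the field generated by its coefficients
  $a_m = a_m(f)$, and let $n = [K:\Q]$. The conjugates of $f$ correspond
  to the embeddings $\sigma : K \rightarrow \overline{\Q}$, and they are
  linearly independent. By the valence formula, a cusp form of weight
  $k$ on $\Gamma_1(N)$ is determined by its first $B = k N^2$
  coefficients. In particular $n \leq B$.

  The numbers $a_1,\dotsc,a_B$ span $K$ over $\Q$. For if $x \in K$ is
  orthogonal to them under the trace form, then
  $\sum_\sigma \sigma(x) f^\sigma$ has its first $B$ coefficients equal
  to zero, and so $x = 0$. Choose a basis of $K$ from among them. It
  consists of algebraic integers all of whose conjugates have absolute
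  value at most $2 B^{k/2}$. Hadamard's inequality gives
  \[
  |\disc K| \leq (4 n B^k)^n, \qquad \text{so that} \qquad
  \log |\disc K| \ll n \log (2N).
  \]

  A prime $\mathfrak{r} | r$ of $K$, with ramification index
  $e_\mathfrak{r}$ and residue degree $d_\mathfrak{r}$, accounts for
  $d_\mathfrak{r}$ orbits of $I_r$ on the embeddings, each of size
  $e_\mathfrak{r}$. The number of conjugates of $f$ that $I_r$ does not
  fix is thus
  \[
  \sum_{e_\mathfrak{r} > 1} e_\mathfrak{r} d_\mathfrak{r}
  \leq 2 \sum_{\mathfrak{r} | r} (e_\mathfrak{r} - 1) d_\mathfrak{r}
  \leq 2 \operatorname{ord}_r (\disc K).
  \]
  So a Galois orbit of size $n$ in $\cF_k(X)$ contributes $O(n \log X)$
  to the sum in the lemma. Summing over the orbits completes the proof.
\end{proof}

\subsubsection{Almost all pairs}

\begin{proof}[Proof of Theorem \ref{thm:boxes}]
  Fix $\eta \in (0,\alpha/4)$ and a large number $J$. For $D > 2$, let
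  $r(D)$ be the largest prime factor of $\prod_{p | D} (p-1)$, or $1$ if
  this product is $1$. We discard four sets of pairs, which we count
  using (B).

  \smallskip
  (1) \emph{Pairs with $r(D) \leq X^\eta$.} Goldfeld \cite{Go} proved
  that for $\gg x/\log x$ primes $p \leq x$, the number $p - 1$ has a
  prime factor exceeding $p^{1/2}$. Let $\mathcal{P}$ be the set of such
  primes in $(X^{2\eta},Y]$. By partial summation,
  $\sum_{p \in \mathcal{P}} 1/p \gg \log (\alpha/2\eta)$ for large $X$.
  If $r(D) \leq X^\eta$, then $D$ has no prime factor in $\mathcal{P}$.
  By the Tur\'an-Kubilius inequality, there are
  $O(Y/\log (\alpha/2\eta))$ such $D \leq Y$. We thus discard
  $O(X^3 Y^3/\log (\alpha/2\eta))$ pairs, with an implied constant
  independent of $\eta$.

  \smallskip
  (2) \emph{Pairs for which $r(D) > X^\eta$ does not divide the order of
  $\psi_g$.} Since $r(D)$ divides $\varphi(D)$, at most
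  $\varphi(D)/r(D)$ characters modulo $D$ have order prime to $r(D)$.
  We discard $O(X^{3-\eta} Y^3)$ pairs.

  \smallskip
  (3) \emph{Pairs for which $r(D) > X^\eta$ and $I_{r(D)}$ does not fix
  $f$.} If $r(D) = r$, then $D$ has a prime factor
  $p \equiv 1 \pmod{r}$. There are at most $Y (1 + \log Y)/r$ such
  $D \leq Y$. By Lemma \ref{lem:inertia}, the number of pairs discarded
  is
  \[
  \ll Y^3 \log X \sum_{r > X^\eta} \frac{m_r(X)}{r}
  \ll X^{3-\eta} Y^3 (\log X)^2.
  \]

  \smallskip
  (4) \emph{Pairs whose common part satisfies $N_0 D_0 > J$.} A given
  common part occurs for $O(X^3 Y^3/(N_0 D_0))$ pairs. The sum of
  $1/(N_0 D_0)$ over all $N_0,D_0$ with the same prime divisors is
  $\prod_p (1 + (p-1)^{-2}) < \infty$. So we discard at most
  $c(J) X^3 Y^3$ pairs, where $c(J) \rightarrow 0$ as
  $J \rightarrow \infty$.

  \smallskip
  Let $\cG$ be the set of $g \in \cF_l(Y)$ for which $r(D)$ exceeds
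  $X^\eta$ and divides the order of $\psi_g$. Partition its members of
  each level $D$ into $I_{r(D)}$-orbits. These are $(X,\eta)$-packets by
  Lemma \ref{lem:orbit}. Suppose that $(f,g)$ has not been discarded and
  that $L(f \otimes g,\half) = 0$. Then $g \in \cG$, and $I_{r(D)}$
  fixes $f$. By \eqref{eq:shimura}, we have $L(f \otimes g',\half) = 0$
  for every $g'$ in the packet of $g$. Apply Theorem \ref{thm:packets}
  to each of the finitely many remaining common parts. Since
  $|\cG| + Y^4/X \ll Y^3$, there are $O_{\eta,J}(X^{3-\delta} Y^3)$ such
  pairs.

  The number of vanishing values, divided by $X^3 Y^3$, is therefore at
  most
  \[
  O(1/\log (\alpha/2\eta)) + c(J) + o(1)
  \]
  as $X \rightarrow \infty$, uniformly in $Y$. Now let
  $\eta \rightarrow 0$ and $J \rightarrow \infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple} and Corollary \ref{cor:product}]
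  Since $k$ and $l$ may be interchanged, Theorem \ref{thm:boxes} applies
  to any box $\cF_k(X) \times \cF_l(Y)$ with
  $\min(X,Y) \geq \max(X,Y)^\alpha$.

  The $\asymp T^6$ pairs with $N,D \leq T$ are covered by the boxes with
  $X = 2^{-i} T$ and $Y = 2^{-j} T$, where $i,j \geq 0$. For fixed $J$,
  the boxes with $i,j \leq J$ contain $o(T^6)$ vanishing values, and the
  others contain $O(8^{-J} T^6)$ pairs in all. Letting
  $J \rightarrow \infty$ proves Theorem \ref{thm:simple}.

  By (B), there are $\asymp T^3 \log T$ pairs with $ND \leq T$. They are
  covered by the boxes in which $X$ and $Y$ are powers of $2$ with
  $XY \leq 4T$. The sum of $X^3 Y^3$ over these boxes is
  $O(T^3 \log T)$. For fixed $\alpha > 0$, the boxes with
  $\min(X,Y) \geq T^\alpha$ therefore contain $o(T^3 \log T)$ vanishing
  values. The others contain $O(T^3 (1 + \alpha \log T))$ pairs in all.
  Letting $\alpha \rightarrow 0$ proves Corollary \ref{cor:product}.
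\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:power}]
  Follow the proof of Theorem \ref{thm:boxes} with $Y = X$ and
  $\eta = 1/3$, considering only the stated levels $D$. Step (1) is not
  needed. Steps (2) and (3) discard $O(X^{17/3} (\log X)^2)$ pairs. In
  place of step (4), discard the $O(X^5)$ pairs with $N = D$; all other
  pairs have common part $(1,1)$. Finally,
  $\delta = 10^{-5}/27 > 10^{-7}$.
\end{proof}

\subsubsection{Twists by an individual form}

\begin{proof}[Proof of Theorem \ref{thm:individual}]
  Let $\mathcal{E}$ be the set of primes $r > X^\eta$ with
  $m_r(X) > \kappa X^3$. By Lemma \ref{lem:inertia}, it has
  $O(1/(\eta \kappa))$ elements. Given $g$ and $r$ as in the theorem, let
  $\cG$ be the $I_r$-orbit of $g$. It is a single packet by Lemma
  \ref{lem:orbit}. At most $\kappa X^3$ forms $f \in \cF_k(X)$ are not
  fixed by $I_r$. For any other $f$, the vanishing of
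  $L(f \otimes g,\half)$ implies that of $L(f \otimes g',\half)$ for all
  $g' \in \cG$, by \eqref{eq:shimura}. Apply Theorem \ref{thm:packets}
  with $Y = X^{1/4}$ and $N_0 = D_0 = 1$, and divide by $|\cG|$. This
  shows that there are $O_\eta(X^{3-\delta})$ such $f$ of level prime to
  $D$.
\end{proof}

\end{document}
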